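\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\probe}{\mathsf{probe}}
\newcommand{\fork}{\mathsf{fork}}
\newcommand{\Fan}{\mathrm{Fan}}
\newcommand{\pad}{\mathrm{pad}}
\newcommand{\dDTW}{\delta_{\mathrm{DTW}}}

\title{Quadratic Lower Bounds for Edit Distance and\\ Dynamic Time Warping from Large Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bringmann and K\"unnemann showed that binary edit distance with any non-trivial choice of four operation costs, and dynamic time warping on five values, need essentially quadratic time under the Strong Exponential Time Hypothesis. Later work reduced the satisfiability of general formulas to these problems. For a formula with $n$ variables and $s$ leaves, the shortest known strings have length $2^{n/2}s^{1+o(1)}$ for longest common subsequence over a growing alphabet, and $2^{n/2}s^{O(1)}$ for edit distance.

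We give a reduction to \emph{binary} strings of length $2^{n/2}\sqrt{sn}\,\log^{O(1)}s$, for all $n\le s\le 2^n$. The dynamic programming table of these strings exceeds the cost $2^ns$ of exhaustive search only by a factor $n\log^{O(1)}s$. Consequently, edit distance needs essentially quadratic time unless formulas with $N$ leaves on $\log N$ variables have a strongly subquadratic satisfiability algorithm. The barrier for shaving logarithmic factors moves from $\log^{7+\eps}N$ to $\log^{5+\eps}N$, and now includes the Levenshtein distance.

The reduction also yields a complete classification. For every fixed table of letter-dependent costs, either the edit distance depends only on the letter counts and takes linear time, or the reduction applies. It applies to dynamic time warping over any three points as well.
\end{abstract}

\section{Introduction}

A conditional lower bound is as informative as its hypothesis is hard to refute. In 2015, the quadratic running times of the standard algorithms for comparing strings and curves were explained by reductions from $k$-SAT~\cite{BI,ABV,BK}, under the Strong Exponential Time Hypothesis (SETH). Refutations of SETH were announced in October 2026~\cite{OpenAI,Anthropic}; see also~\cite{MIT}. The lower bounds survive under the Orthogonal Vectors Hypothesis, and under hypotheses on general formulas of subexponential size~\cite{AHVW,AB}. It is natural to ask how much further the hypothesis can be weakened.

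Exhaustive search decides a formula with $n$ variables and $s$ leaves in time about $2^ns$. The known reductions produce strings of length at least $2^{n/2}s$, on which dynamic programming takes time at least $2^ns^2$. They therefore give quadratic lower bounds only from formulas with $s=2^{o(n)}$. We remove almost all of this loss, which lets us start from formulas as large as $2^n$.

\paragraph{Large Formula Hypothesis (LFH):} \emph{There is no $\eps>0$ such that satisfiability of De Morgan formulas with $n$ variables and at most $2^n$ leaves can be decided in time $O(2^{(2-\eps)n})$.}

\medskip
LFH follows from the corresponding hypotheses for CNFs, for NC circuits, and for formulas of size $2^{o(n)}$ (Section~\ref{sec:hyp}). We know of no converse. All our reductions are unconditional and deterministic. They concern the following problems.

\paragraph{Edit Distance}
A \emph{cost table} over finite alphabets $\Sigma,\Gamma$ assigns a rational cost $\alpha_a$ to deleting $a\in\Sigma$ from the first string, $\beta_b$ to deleting $b\in\Gamma$ from the second, and $\sigma_{ab}$ to pairing $a$ with $b$. The edit distance $\delta(x,y)$ is the least cost of consuming both strings from left to right with these operations. Special cases are the Levenshtein distance, longest common subsequence (LCS), and global alignment under any substitution matrix with linear gap costs. Bringmann and K\"unnemann~\cite{BK} classified the tables in which deletion costs do not depend on the letter and $\sigma_{ab}$ depends only on whether $a=b$.

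\paragraph{Dynamic Time Warping (DTW)}
Here two sequences are traversed simultaneously, either of them may pause, and each step costs $d(a,b)$ for the current entries $a,b$. We require only that $d$ is a \emph{dissimilarity}: it is rational, $d(a,a)=0$, and $d(a,b)>0$ for $a\ne b$. This covers both $|a-b|$ and $(a-b)^2$ on the integers.

\subsection{Our Results}

\paragraph{Edit Distance}
Call a cost table \emph{order-sensitive} if $\delta(aa',bb')\ne\delta(aa',b'b)$ for some letters $a,a',b,b'$. This test on strings of length two decides the complexity of the problem.

\begin{thm}\label{thm:edit}
Fix a cost table. If it is not order-sensitive, then $\delta(x,y)$ depends only on the letter counts of $x$ and $y$ and can be computed in linear time. Otherwise, given a formula with $n$ variables and $s\ge n$ leaves, one can construct in time $\tilde O(N)$ a number $C$ and strings $x,y$, each over two letters and of length at most
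\[
N=O\big((\sqrt{2^n s n}+sn)\log^5 s\big),
\]
such that $\delta(x,y)\le C$ if and only if the formula is satisfiable.
\end{thm}

\paragraph{Dynamic Time Warping}
Over a two-point metric, DTW takes linear time~\cite{Kus21}. A third point always makes it hard.

\begin{thm}\label{thm:dtw}
The reduction of Theorem~\ref{thm:edit} exists, with the same bounds, for DTW under any fixed dissimilarity on three points. In particular, it exists for one-dimensional curves with values in $\{0,1,2\}$.
\end{thm}

\paragraph{Consequences}
For LCS and the Levenshtein distance on binary strings, the best known running time is $O(N^2/\log^2N)$~\cite{MP}. Abboud and Bringmann~\cite{AB} base barriers for further improvements on the following \emph{cubic formula hypothesis}: formulas of size $n^{3+\Omega(1)}$ cannot be decided in time $2^n/n^{\Omega(1)}$.

\begin{cor}\label{cor:main}
Consider order-sensitive edit distance, DTW on three points, or longest palindromic or tandem subsequence on binary strings. Let $0<\eps<1$.
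\begin{enumerate}
\item[(1)] An $O(N^{2-\eps})$ algorithm decides formulas of every size $s\le2^n$ in time $(2^ns)^{1-\eps/2}n^{O(1)}$, and so refutes LFH.
\item[(2)] An $O(N^2/\log^{5+\eps}N)$ algorithm refutes the cubic formula hypothesis, in the Word RAM model of~\cite{AB}.
\end{enumerate}
\end{cor}

In the \emph{Formula-Pair} problem~\cite{AB}, we are given a formula and two lists of vectors, and we ask whether some pair of vectors, one from each list, satisfies the formula. Orthogonal Vectors is a special case. Hence the next theorem shows that our classification also holds under the Orthogonal Vectors Hypothesis.

\begin{thm}\label{thm:pair}
Formula-Pair with lists of size $m$ and $s\ge2$ leaves reduces in near-linear time to one instance of length $O(ms\log^3s)$ of any order-sensitive edit distance, or of DTW on any three points.
\end{thm}

\paragraph{Unbalanced Inputs}
For DTW we can also give the two factors of $2^n\cdot s$ to different curves.

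\begin{thm}\label{thm:unbalanced}
Satisfiability of a formula with $n$ variables and $s$ leaves, $n\le s\le2^n/n$, reduces in near-linear time to DTW on one-dimensional curves with values in $\{0,1,2,4\}$ and lengths $O(2^n\log^5s)$ and $O(sn\log^5s)$. For every $0<\gamma<1$ and $\eps>0$, an $O((NM)^{1-\eps})$ algorithm for such curves of lengths $N$ and $M=N^{\gamma\pm o(1)}$ refutes Formula-SETH (see Section~\ref{sec:hyp}).
\end{thm}

\subsection{Technical Contribution}

Earlier reductions build a pair of strings for each gate from the strings of its children. Over a fixed alphabet, the padding then multiplies the length by a constant at every level. We do not compose string gadgets. Instead we simulate, once and with constant overhead, a simple \emph{walk} along a tape. The first string encodes the tape. The second encodes a program that probes the tape and sometimes lets the walk skip a position.

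A formula is evaluated by confining the walk to a corridor of width $O(\log s)$. The corridor has small width but great length, so many translates of it fit into the part of the table that earlier reductions devote to a single assignment. We let the translates evaluate different assignments. This is the source of the square root.

For a general cost table, we do not know the exact cost of a skip, and we do not need to. The number of skips is fixed by the lengths of the strings, so the unknown constants cancel. A normal form for the table ensures that the tape contents can never make a skip cheaper.

\subsection{Related Work}

Abboud, Hansen, Vassilevska Williams, and Williams~\cite{AHVW} showed that the alignment gadgets of~\cite{BK} can simulate branching programs. For formulas, this gives binary strings of length $2^{n/2}s^{c}$ with a large constant $c$. The closest work to ours is by Abboud and Bringmann~\cite{AB}. For LCS over $q$ letters they obtain length $2^{n/2}s^{1+O(1/\log\log q)}$, and hence a barrier at $N^2/\log^{7+\eps}N$ when $q=\omega(1)$. They ask for an efficient reduction to edit distance, and suggest that an efficient OR gadget may not exist there. Theorem~\ref{thm:edit} gives such a reduction, and it is polynomially shorter than theirs even for LCS once $s\ge n^{1+\Omega(1)}$. Under LFH, length $2^{n/2}s$ would give a lower bound of only $N^{4/3-o(1)}$. We are not aware of an earlier classification of letter-dependent costs.

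Kuszmaul~\cite{Kus19} reduced metric edit distance to DTW by inserting a null letter, and deduced hardness for three letters. Lemma~\ref{lem:dtw} is a variant of his reduction that needs no triangle inequality. Wang~\cite{Wang} proves hardness of approximation for DTW over all metrics with three points, for run-length encoded inputs or under a gap hypothesis. Theorem~\ref{thm:unbalanced} uses the DTW gadget of~\cite{BK} as a black box.

We also use several standard ideas: splitting and listing the variables~\cite{Wil}, viewing a formula as a series-parallel network, evaluating the larger subformula first as in register allocation~\cite{SU}, and synchronizing strings by unique markers.

\subsection{Organization}

Section~\ref{sec:prelim} contains definitions and compares the hypotheses. Section~\ref{sec:framework} introduces walk gadgets and derives the reductions from them. We construct the gadgets for edit distance in Section~\ref{sec:edit} and for DTW in Section~\ref{sec:dtw}.

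\section{Preliminaries}\label{sec:prelim}

Strings are indexed from $0$, logarithms are to base $2$, and $\tilde O$ hides polylogarithmic factors.

\paragraph{Formulas}
A formula is an ordered binary tree of AND and OR gates whose leaves are literals or constants. Its size is its number of leaves. We assume $2\le n\le s$, since unused variables can be dropped. The \emph{right depth} $r(F)$ is the largest number of steps to a right child on a path from the root to a leaf. If we order the children of each gate so that the left one has at least as many leaves as the right one, then $r(F)\le\log s$. A left-deep OR $((F_1\vee F_2)\vee F_3)\vee\cdots$ has right depth at most $1+\max_i r(F_i)$.

\paragraph{Edit Distance}
An \emph{alignment} of $x$ and $y$ is a sequence of operations that consumes both strings. Each operation deletes the next letter of $x$, deletes the next letter of $y$, or pairs the next two letters. The least cost of an alignment is $\delta(x,y)$. The cost table is fixed, and hidden constants may depend on it.

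\paragraph{Dynamic Time Warping}
A \emph{traversal} is a sequence of index pairs from $(0,0)$ to $(|x|-1,|y|-1)$ in which each step adds $(1,0)$, $(0,1)$, or $(1,1)$. Its cost is the sum of $d(x[i],y[j])$ over its pairs $(i,j)$. The least cost is $\dDTW(x,y)$.

\subsection{Hardness Assumptions}\label{sec:hyp}

\emph{Formula-SETH} states that there is no $\eps>0$ such that formulas of every size $2^{o(n)}$ can be decided in time $O(2^{(1-\eps)n})$. Polynomial-size CNFs, circuits of depth $o(n)$, and nondeterministic branching programs of size $2^{o(\sqrt n)}$ all convert to formulas of size $2^{o(n)}$. So Formula-SETH follows from the analogous hypothesis for any of these classes; these are the classes treated in~\cite{AHVW}.

\begin{lem}
Formula-SETH implies LFH.
\end{lem}
\begin{proof}
Suppose LFH fails for some $\eps<1$. Given a formula with $n$ variables and size $s\le2^n$, let $j=\lfloor(n-\log s)/2\rfloor$. Take the OR of the $2^j$ restrictions of its first $j$ variables. The result has $n-j$ variables and $2^js\le2^{n-j}$ leaves. Since $2^{2(n-j)}\le4\cdot2^ns$, it can be decided in time $O((2^ns)^{1-\eps/2})$. For $s=2^{o(n)}$ this refutes Formula-SETH.
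\end{proof}

\section{Framework}\label{sec:framework}

\paragraph{Walks}
A \emph{tape} is a binary string $\xi$, whose zeroes we call \emph{holes}. A \emph{program} is a string $\pi$ of \emph{cells} from $\{\idle,\probe,\fork\}$. A \emph{walk} is a sequence $0=i_0<i_1<\dots<i_{|\pi|}=|\xi|$ with $i_{j+1}=i_j+1$, except that at a fork $j$ we also allow $i_{j+1}=i_j+2$. In the latter case the walk \emph{skips} at $j$. It is \emph{safe} if $\xi[i_j]=1$ for every probe $j$.

Let $R\ge2$ be an integer. A program is \emph{$R$-separated} if every fork has distance more than $2R$ from all other forks, from all probes, and from both ends. A walk is \emph{$R$-clean} if, for every fork $j$, there is no hole within distance $R$ of $i_j$.

\begin{defn}\label{def:gadget}
A distance measure $\delta$ admits a \emph{walk gadget} if there is a constant $R\ge2$ with the following property. For any tape $\xi$ and $R$-separated program $\pi$, we can compute in linear time sequences $x=x(\xi)$ and $y=y(\pi)$, of lengths $O(|\xi|+1)$ and $O(|\pi|+1)$, and a number $C$, such that
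\begin{enumerate}
\item[(1)] if there is a safe and $R$-clean walk, then $\delta(x,y)\le C$;
\item[(2)] if $\delta(x,y)\le C$, then there is a safe walk;
\item[(3)] $C$ and the letter counts of $x$ depend on $\xi$ only through its length and its number of holes.
\end{enumerate}
\end{defn}

Nothing is required when there are safe walks but none of them is clean. This slack is what makes the gadget easy to build for every cost table.

\paragraph{Formula Matching}
Our reductions pass through the following problem. The input consists of a binary \emph{text} $T$, a length $L\le|T|$, a set of \emph{shifts} $S\subseteq\{0,\dots,|T|-L\}$, and a \emph{pattern} $F$. The pattern is a tree of AND and OR gates whose leaves carry positions in $\{0,\dots,L-1\}$, strictly increasing from left to right. Under shift $z$, a leaf with position $p$ has the value $T[z+p]$. The question is whether $F$ is true under some $z\in S$.

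\begin{thm}\label{thm:framework}
If $\delta$ admits a walk gadget, then Formula Matching reduces to deciding $\delta(x,y)\le C$ for one pair of sequences of length $O(|T|\,(r(F)+1)^3)$. The reduction takes time near-linear in this bound. The sequence $y$ depends on $T$ only through $|T|$. The number $C$ and the letter counts of $x$ depend on $T$ only through its length and its number of zeroes.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:framework}}

Let $r=r(F)$, $W=2r+3$, and $\kappa=(r+2)W$.

\paragraph{Corridors}
A \emph{corridor} is a sequence of \emph{rounds}, each of which is a set of \emph{lanes} from $\{0,\dots,W-1\}$. In a round, one of the lanes may be \emph{conditional} on a leaf of $F$. Given values for the leaves, a \emph{run} starts in lane $0$. In each round it changes its lane by at most one and must land in a lane of that round. It may land in a conditional lane only if the leaf is true.

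We define a corridor $\Pi(F')$ for every subformula $F'$.
\begin{itemize}
\item For a leaf, take the rounds $\{0,1\},\{0,2\}$, where lane $1$ is conditional on the leaf.
\item For $F_1\wedge F_2$, take $\Pi(F_1)$. Append $\Pi(F_2)$ with all lanes raised by $2$ and with lane $0$ added to every round. Then append $\{0,4\},\{0,3\},\{0,2\}$.
\item For $F_1\vee F_2$, let $u=2r(F_2)+4$. Take $\Pi(F_1)$ and append $\{0,3\},\dots,\{0,u\}$. Append $\Pi(F_2)$ with lane $u$ added to every round. Then append $\{0,2,u-1\},\dots,\{0,2,3\},\{0,2\}$.
\end{itemize}

\begin{claim}
$\Pi(F')$ uses only lanes up to $2r(F')+2$, contains lane $0$ unconditionally in each round, and ends with $\{0,2\}$. A run through it can end in lane $2$ if and only if $F'$ is true.
\end{claim}
\begin{proof}
We use induction. The case of a leaf and the first three assertions are immediate from the construction. At a gate, a run can be in lane $2$ after $\Pi(F_1)$ exactly if $F_1$ is true, and every other run is in lane $0$.

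At an AND gate, lane $1$ is absent after $\Pi(F_1)$, so a run in lane $0$ stays there. A run in lane $2$ can reach lane $4$ at the end of the raised corridor exactly if $F_2$ is true. The round $\{0,4\}$ stops the runs that are still in lane $2$, and the last two rounds lead from lane $4$ to lane $2$.

At an OR gate, a run in lane $2$ is led to lane $u$. It waits there, because $\Pi(F_2)$ uses only lanes up to $u-2$. A run in lane $0$ can be in lane $2$ after $\Pi(F_2)$ exactly if $F_2$ is true. The final rounds merge lane $u$ into lane $2$, and they omit lane $1$.
\end{proof}

Append the round $\{2\}$ to $\Pi(F)$. A run through the whole corridor now exists if and only if $F$ is true.

Next we synchronize the corridor with the text. A leaf is the last leaf of at most $r$ gates. Hence the stretch from its conditional round up to the next conditional round, or to the end, has at most $2+rW+W\le\kappa$ rounds. The round just before a conditional round has no conditional lane and no two adjacent lanes, so repeating it changes nothing. By such repetitions, with $\{0\}$ repeated at the start and $\{2\}$ at the end, we obtain exactly $\kappa L$ rounds, in which the leaf with position $p$ is tested in round number $\kappa p$.

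\paragraph{Encoding a round}
Let $R$ be the constant of the gadget, and set
\[
q_0=9R+W+2,\qquad q_1=q_0+W+2,\qquad G=q_1+W+2 .
\]
A \emph{frame} for a bit $b$ is a tape of length $G$ that has $0$ at position $q_0$, $b$ at position $q_1$, and $1$ elsewhere. A round is encoded by $G-1$ program cells, which are idle with the following exceptions:
\begin{itemize}
\item cells $3R$ and $6R$ are forks;
\item cell $q_0-1-\ell$ is a probe for every $\ell\in\{-1,\dots,W\}$ that is not a lane of the round;
\item cell $q_1-1-\ell$ is a probe if $\ell$ is the conditional lane.
\end{itemize}

Suppose a walk begins these cells at position $\ell\in\{0,\dots,W-1\}$ of a frame and skips $e\in\{0,1,2\}$ times. Put $\ell'=\ell+e-1$. At a cell $j>6R$, the walk is at position $j+1+\ell'$ of the frame. In particular, it begins the next round at position $\ell'$ relative to the next frame.

The probe at cell $q_k-1-\ell^*$ reads position $q_k+\ell'-\ell^*$. Since $|\ell'-\ell^*|\le W+1$, this position lies in the frame and can be a hole only if $\ell'=\ell^*$. Thus all probes succeed if and only if $\ell'$ is a lane of the round and, in case it is the conditional lane, $b=1$. At the two forks, the walk is between positions $3R$ and $6R+W$, and so it is more than $R$ away from every hole.

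\paragraph{Choosing the shift}
Let $Z=\kappa G(|T|-L)$ and $\Phi=3R(Z+1)$. Let $\Fan$ consist of $\Phi$ cells, with forks at $3R,6R,\dots,3RZ$ and idle cells elsewhere. Let $\mathrm{Sel}$ be a tape of length $Z+1$ with ones exactly at the positions $\kappa Gz$, $z\in S$. Let $\mathrm{Data}$ consist of $\kappa$ frames for each bit of $T$, in order. Let $\mathrm{Rounds}$ be the encoding of the $\kappa L$ rounds. We set
\begin{align*}
\xi&=1^{\Phi+Z}\ \ \mathrm{Sel}\ \ \mathrm{Data}\ \ 1^{\Phi+Z+2},\\
\pi&=\Fan\ \ \idle^Z\ \ \probe\ \ \idle^Z\ \ \mathrm{Rounds}\ \ \idle^Z\ \ \Fan .
\end{align*}
The program is $R$-separated, and both lengths are $O(\kappa G|T|)=O(|T|(r+1)^3)$.

\paragraph{Correctness}
Consider a safe walk, and let $d\in\{0,\dots,Z\}$ be its number of skips in the first fan. The single probe reads $\mathrm{Sel}[d]$, so $d=\kappa Gz$ for some $z\in S$. The walk begins $\mathrm{Rounds}$ at position $d$ of $\mathrm{Data}$, that is, in lane $0$ of frame $\kappa z$. By induction over the rounds, it follows a run through the corridor, and round $\kappa p$ uses a frame for the bit $T[z+p]$. Hence $F$ is true under $z$.

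Conversely, let $F$ be true under $z\in S$. Skip $d=\kappa Gz$ times in the first fan, and then follow a run, which ends in lane $2$. The walk begins the last fan at position $d+2$ of the final block of ones. With $Z-d$ further skips, it ends exactly at $|\xi|$. This walk is safe. It is also clean: we checked this for the forks in the rounds, and at the forks of the fans it is deep inside the outer blocks of ones.

Applying the gadget to $\xi$ and $\pi$ gives the reduction. The last two assertions of the theorem follow from property~(3), since $\pi$ does not depend on the bits of $T$. \qed

\subsection{From Satisfiability to Formula Matching}

We begin with the easier reduction.

\begin{lem}\label{lem:pair}
Formula-Pair with lists of size $m$ and $s$ leaves reduces in near-linear time to Formula Matching with $|T|=4ms$ and $r(F)\le1+\log s$.
\end{lem}
\begin{proof}
Order the formula to have right depth at most $\log s$, and number its leaves from $0$. The \emph{section} for a vector $a$ of the first list has two bits per leaf. For a leaf that reads the first vector, both bits are its value under $a$. For any other leaf, the bits are $01$. The text lists the sections for $a_0,\dots,a_{m-1}$ twice.

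For the vector $b_j$ of the second list, take a copy of the formula in which leaf $t$ has position $2sj+2t+v$. Here $v=0$ if the leaf reads the first vector, and otherwise $v$ is its value under $b_j$. The pattern is the left-deep OR of these copies, with $L=2sm$ and $S=\{2si:0\le i<m\}$. Under shift $2si$, copy $j$ evaluates the formula on $(a_{(i+j)\bmod m},b_j)$.
\end{proof}

This construction uses only one shift per section. For satisfiability, we can put a constant fraction of the entries of a section to use as starting points.

\begin{lem}\label{lem:sat}
Satisfiability of a formula $\varphi$ with $n$ variables and $s$ leaves reduces in near-linear time to Formula Matching with $|T|=O((\sqrt{2^nsn}+sn)\log^2s)$ and $r(F)=O(\log s)$.
\end{lem}
\begin{proof}
Order $\varphi$ to have right depth at most $\log s$. Number its leaves and its variables from $0$. Let $Q=sn$ and $k=\min\{n,\lfloor\log Q\rfloor\}$. Choose a set $U$ of $k$ variables, and split the others into sets $A,B$ whose sizes differ by at most one. We identify assignments to these sets with integers $u<2^k$, $a<2^{|A|}$, and $b<2^{|B|}$.

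\emph{The text.} The section for $a$ consists of $2Q$ \emph{entries}, numbered $P=0,\dots,2Q-1$. The \emph{record} of entry $P$ lists
\begin{itemize}
\item the binary digits of $P$ and of $P\bmod n$,
\item the value that $a$ gives to variable number $P\bmod n$, or $0$ if that variable is not in $A$,
\item a constant $0$, and the complements of all the preceding bits.
\end{itemize}
All records have the same length $O(\log s)$. An entry is its record repeated $\mu$ times, for a sufficiently large $\mu=O(\log s)$. Any formula with at most $\mu$ leaves over the bits of the record can then be written as a pattern inside the entry, by reading successive leaves from successive copies.

The text has $2^{|A|}+2^{|B|}$ sections, and section number $g$ is the section for $g\bmod2^{|A|}$. The set $S$ consists of the starting positions of the entries $u<2^k$ in the sections $g<2^{|A|}$. We let $L$ be the length of $2^{|B|}$ sections.

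\emph{The pattern.} We take the left-deep OR, over all $b$, of formulas $\varphi_b$. To obtain $\varphi_b$, replace leaf $t$ of $\varphi$ by a small formula that reads the $n$ entries at offsets $2Qb+tn,\dots,2Qb+tn+n-1$ from the shift. Under the shift $(g,u)$, these are the entries $u+tn,\dots,u+tn+n-1$ of section $g+b$. They stay within that section because $u<Q$. There are three cases.
\begin{itemize}
\item A constant, or a literal from $B$, is replaced by the appropriate constant bit of the first of these entries.
\item A literal of variable number $v$ in $A$ is replaced by a left-deep OR over the $n$ entries. For each entry, a conjunction of $O(\log n)$ bits checks that $P\bmod n=v$ and that the stored value satisfies the literal.
\item A literal from $U$ asks for a binary digit $v$ of $u=P-tn$, where $P$ is the number of the first of the entries. It is true exactly if $P\bmod2^{v+1}$ lies in a certain fixed cyclic interval. This is an AND or an OR of two comparisons with constants, so it has a formula with $O(\log s)$ leaves over the digits of $P$ and their complements.
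\end{itemize}
The positions of the leaves increase from left to right, and $r(F)=O(\log s)$.

Under the shift $(g,u)$, the formula $\varphi_b$ evaluates $\varphi$ on the assignment $((g+b)\bmod2^{|A|},b,u)$. Every assignment arises in this way. Finally, $|T|=O(2^{(n-k)/2}Q\log^2s)$, which gives the stated bound for both possible values of $k$.
\end{proof}

By Theorem~\ref{thm:framework} and these two lemmas, the reductions in Theorems~\ref{thm:edit}, \ref{thm:dtw}, and~\ref{thm:pair} follow once we have constructed walk gadgets. We do so in Lemmas~\ref{lem:editgadget} and~\ref{lem:dtw}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Binary LCS reduces in linear time to longest palindromic subsequence and to longest tandem subsequence on binary strings~\cite[Section 7]{BK}. So it suffices to treat edit distance and DTW.

For $s\le2^n$ we have $N\le\sqrt{2^ns}\,n^{O(1)}$, which gives~(1). For~(2), let $s=n^{3+\eps/2}$, so that $N^2=2^nsn^{1+o(1)}$ and $\log N=\Theta(n)$. In the model of~\cite{AB}, the satisfiability algorithm has words of $\Theta(\log n)$ bits, and it simulates one operation on $\Theta(\log N)$-bit words in time $n^{1+o(1)}$. The total time is $2^nsn^{2+o(1)}/n^{5+\eps}=2^n/n^{\eps/2-o(1)}$.
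\end{proof}

\section{Edit Distance}\label{sec:edit}

We first solve the easy tables and bring the others into a normal form. We then construct a walk gadget for that normal form.

\subsection{Easy Reductions}

Define the \emph{gain} of a pair of letters as $w_{ab}=\max\{0,\alpha_a+\beta_b-\sigma_{ab}\}$. Then $\delta(x,y)$ is the cost of deleting all letters, minus the largest total gain of a non-crossing matching between the positions of $x$ and $y$. Consider the following condition on letters $a,a'\in\Sigma$ and $b,b'\in\Gamma$:
\begin{equation}\label{eq:hard}
w_{ab}>0,\qquad w_{a'b'}>0,\qquad w_{ab}+w_{a'b'}>w_{ab'}+w_{a'b}.
\end{equation}

\begin{lem}\label{lem:easy}
If some letters satisfy \eqref{eq:hard}, then the table is order-sensitive. Otherwise, $\delta(x,y)$ depends only on the letter counts and can be computed in linear time.
\end{lem}
\begin{proof}
Under \eqref{eq:hard}, the best gain for $(aa',bb')$ is $w_{ab}+w_{a'b'}$. The best gain for $(aa',b'b)$ is $\max\{w_{ab'}+w_{a'b},w_{ab},w_{a'b'}\}$, which is smaller.

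Now suppose that \eqref{eq:hard} never holds. Among all matchings of maximum gain, crossing or not, choose one with the fewest pairs and, subject to that, the fewest crossings. All its pairs have positive gain. If two of them crossed, exchanging their partners would reduce the number of crossings without reducing the gain. Hence this matching is non-crossing.

The best gain is therefore the value of a transportation problem whose supplies and demands are the letter counts. Its network has constant size, so successive shortest paths solve it with $O(|x|+|y|)$ augmentations of constant time each.
\end{proof}

In particular, \eqref{eq:hard} characterizes the order-sensitive tables, and the first part of Theorem~\ref{thm:edit} is proved.

Call a table over $\Sigma=\Gamma=\{0,1\}$ \emph{normal} if $\sigma_{00}=\sigma_{11}=0$, the other six costs are positive integers, and
\begin{equation}\label{eq:normal}
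\sigma_{01}\le\alpha_0+\beta_1,\qquad\sigma_{10}\le\alpha_1+\beta_0,\qquad\alpha_1\le\alpha_0+\sigma_{10}.
\end{equation}

\begin{lem}\label{lem:normal}
Every order-sensitive table can be restricted to two letters on each side so that its distance is a positive multiple of the distance of a normal table, plus a linear function of the letter counts.
\end{lem}
\begin{proof}
Take letters satisfying \eqref{eq:hard}. They have $a\ne a'$ and $b\ne b'$. Rename $a,b$ to $0$ and $a',b'$ to $1$. We have $w_{00}>w_{10}$ or $w_{11}>w_{01}$, and after exchanging the names $0$ and $1$ we may assume the former. Let $\omega=w_{00}+w_{11}$, and choose a rational $\theta$ with $w_{01}/\omega<\theta<1-w_{10}/\omega$. Define a new table by
\[
\alpha_0=\theta w_{00},\quad\beta_0=(1-\theta)w_{00},\quad\alpha_1=(1-\theta)w_{11},\quad\beta_1=\theta w_{11},\quad\sigma_{ab}=\alpha_a+\beta_b-w_{ab}.
\]
It has the same gains as the old one, so the two distances differ by a linear function of the letter counts. We have $\sigma_{00}=\sigma_{11}=0$, $\sigma_{01}=\theta\omega-w_{01}>0$, and $\sigma_{10}=(1-\theta)\omega-w_{10}>0$. The first two inequalities in \eqref{eq:normal} hold because gains are nonnegative. The third holds because $\alpha_0+\sigma_{10}-\alpha_1=w_{00}-w_{10}$. It remains to clear denominators.
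\end{proof}

\subsection{Hardness Proof}

Fix a normal table. Let $H$ be a sufficiently large constant, and set $h=R=H^3$. Throughout this subsection, the constants hidden in $O(\cdot)$ depend on the table but not on $H$.

\begin{defn}\label{def:blocks}
For $1\le k\le H$, the $k$-th \emph{marker} is $\mu_k=1\,0^{k+1}\,1$. For a bit $u$, define the \emph{block}
\[
B(u)=\mu_1\cdots\mu_H\ \ u\ \ 1\ \ 0^{2h}1^{2h}.
\]
We call the position of $u$ its \emph{slot}. The string $x(\xi)$ is the concatenation of the blocks $B(\xi[i])$. The string $y(\pi)$ has one block for each cell: $B(0)$ for $\idle$, $B(1)$ for $\probe$, and $B(0)\,0^h1^h$ for $\fork$.
\end{defn}

The part of a block before $0^{2h}1^{2h}$ has length $O(H^2)=O(h/H)$. So a fork inserts about half a block into $y$. To get back in phase, an alignment must move half a block in one direction or the other. These two options represent skipping and not skipping.

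\begin{lem}\label{lem:editgadget}
Definition~\ref{def:blocks} gives a walk gadget. By Lemma~\ref{lem:normal}, every order-sensitive edit distance therefore admits one.
\end{lem}

The rest of this section proves the lemma. We first determine the cost of moving by half a block. Let
\begin{align*}
\rho&=\min\{\alpha_0+\alpha_1,\ 2\alpha_1+\sigma_{01},\ 2\alpha_0+\sigma_{10}\},\\
\rho'&=\min\{\beta_0+\beta_1,\ 2\beta_0+\sigma_{01},\ 2\beta_1+\sigma_{10}\}.
\end{align*}

\begin{claim}\label{cla:count}
\textup{(1)} We have $\delta(0^{2h}1^{2h},\,0^h1^h)\le h\rho$ and $\delta(0^{2h}1^{2h},\,0^{2h}1^{2h}0^h1^h)\le h\rho'$.

\textup{(2)} Suppose that, for both letters $a$, the number of $a$'s in $x'$ minus the number in $y'$ is within $\eta$ of $D$. Then $\delta(x',y')\ge\max\{D\rho,-D\rho'\}-O(\eta)$.
\end{claim}
\begin{proof}
(1) Each term of the minimum is achieved by deleting $2h$ letters and pairing the rest in order. For the first bound, reduce the first string to $0^h1^h$, to $0^{2h}$, or to $1^{2h}$. For the second, reduce the second string to $0^{2h}1^{2h}$, to $0^h1^{3h}$, or to $0^{3h}1^h$.

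(2) Put
\begin{align*}
g_0&=\min\{\alpha_0,\alpha_1+\sigma_{01}\},&g_1&=\min\{\alpha_1,\alpha_0+\sigma_{10}\},\\
g'_0&=\min\{\beta_0,\beta_1+\sigma_{10}\},&g'_1&=\min\{\beta_1,\beta_0+\sigma_{01}\}.
\end{align*}
Then $g_0+g_1=\rho$ and $g'_0+g'_1=\rho'$. For all $a,b$ we have $0<g_a\le\alpha_a$ and $g_a-g_b\le\sigma_{ab}$, as well as $0<g'_b\le\beta_b$ and $g'_b-g'_a\le\sigma_{ab}$. Let $D_0,D_1$ be the two count differences. Summing these inequalities over the operations of an alignment shows that its cost is at least $g_0D_0+g_1D_1$, and at least $-g'_0D_0-g'_1D_1$.
\end{proof}

\paragraph{Pieces}
An alignment \emph{copies} a marker of $y$ if it pairs the letters of that marker with equal, consecutive letters of $x$. The string $\mu_k$ occurs in $x$ only as the $k$-th marker of a block. So a copied marker is always paired with the same marker of some block of $x$.

A \emph{piece} is an alignment of substrings $x'$ and $y'$ with the following properties. For some $k,k'$, the string $x'$ runs from the start of marker $k$ in a block $i$ to the start of marker $k'$ in a block $i'$. The string $y'$ runs likewise from marker $k$ in a block $j$ to marker $k'$ in a block $j'$. No marker of $y'$ is copied, except possibly one at its very beginning. Here the end of a string counts as the start of marker $1$ in one more block. Cutting an alignment of $x$ and $y$ just before each copied marker decomposes it into pieces.

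For a piece, we write $K$ for its cost, $t=j'-j$ for the number of slots in $y'$, and $f$ for the number of forks among the cells $j,\dots,j'-1$. Its \emph{drift} is $\Delta=(i'-i)-t$.

\begin{claim}\label{cla:piece}
With $e=2\Delta-f$, every piece satisfies
\begin{align}
K-\sigma_{10}t&\ge Ht/2-H,\label{eq:long}\\
K-\sigma_{10}t&\ge h\max\{e\rho,-e\rho'\}-O\big(\tfrac hH(|\Delta|+f+1)\big).\label{eq:drift}
\end{align}
\end{claim}
\begin{proof}
The string $y'$ contains at least $H(t-1)$ markers that are not copied. Each has an operation of positive cost on one of its letters or between two of its letters. Thus
\begin{equation}\label{eq:markers}
K\ge H(t-1),
\end{equation}
and \eqref{eq:long} follows for $H\ge2\sigma_{10}$.

Let $M=\max\{e\rho,-e\rho'\}$, so that $0\le M=O(|\Delta|+f)$. If $t\ge2+2hM/H$, then \eqref{eq:long} implies \eqref{eq:drift}. Otherwise $t=O(\frac hH(|\Delta|+f+1))$. A block contains $2h+O(h/H)$ copies of each letter, a fork adds $h$ of each, and the piece has $2t+\Delta$ slots in total. So both count differences are $eh+O(t+\frac hH|\Delta|)$, and Claim~\ref{cla:count}(2) gives \eqref{eq:drift}.
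\end{proof}

For $\Delta\in\{0,1\}$, let $c_\Delta$ be the minimum of $K-\sigma_{10}t$ over all pieces that have drift $\Delta$, have $f=1$, and contain no slot of a hole or of a probe. The minimum ranges over all tapes and programs. It exists by \eqref{eq:long}, since costs are integers.

\begin{claim}\label{cla:c}
We have $c_0=h\rho'+O(h/H)$ and $c_1=h\rho+O(h/H)$. Both minima are attained by pieces with $t<R$.
\end{claim}
\begin{proof}
The lower bounds are \eqref{eq:drift}. For the upper bounds, let $y'$ run from the last marker of a fork's block to the end of that block. Since $y'$ contains no other marker, any alignment with a suitable $x'$ is a piece. The strings are
\[
y'=\mu_H\,0\,1\,0^{2h}1^{2h}\,0^h1^h,\qquad x'=\mu_H\,1\,1\,0^{2h}1^{2h}\,B(1)^{\Delta}.
\]
For $\Delta=0$, apply the second bound of Claim~\ref{cla:count}(1). For $\Delta=1$, delete the $O(h/H)$ letters of $B(1)$ before its long runs and apply the first bound. Finally, \eqref{eq:long} shows that a minimizing piece has $t=O(h/H)$, which is less than $R$ for large $H$.
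\end{proof}

In particular, $c_0$ and $c_1$ are constants that can be found by a finite search.

\paragraph{Excess}
Let $z_x$ and $z_y$ be the numbers of slots of $x'$ and $y'$ that contain $0$. The \emph{excess} of a piece is
\[
E=K+\sigma_{10}(z_x-z_y)-c_0f-(c_1-c_0)\Delta .
\]
Every term is additive under concatenation. Hence the excesses of the pieces of an alignment of $x$ and $y$ sum to its cost minus
\[
C:=\sigma_{10}\big(\#\text{non-probes}-\#\text{holes}\big)+c_0\cdot\#\text{forks}+(c_1-c_0)(|\xi|-|\pi|).
\]
Property~(3) of Definition~\ref{def:gadget} is clear from this formula and from Definition~\ref{def:blocks}.

Suppose that a slot of $x$ containing $u$ is paired with a slot of $y$ containing $v$. Their contribution to the excess is
\begin{equation}\label{eq:slot}
\sigma_{uv}+\sigma_{10}\big([u=0]-[v=0]\big)=
\begin{cases}\sigma_{01}+\sigma_{10}&\text{if }(u,v)=(0,1),\\0&\text{otherwise.}\end{cases}
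\end{equation}
So a pair of slots is penalized exactly when a probe meets a hole.

\begin{claim}\label{cla:excess}
If $\pi$ is $R$-separated, then every piece has $E\ge0$. If $E=0$, then one of the following holds:
\begin{enumerate}
\item[(a)] $f=1$, $\Delta\in\{0,1\}$, and $y'$ contains no slot of a probe;
\item[(b)] $f=\Delta=0$, $t\le1$, and if $t=1$ then the two slots are not a hole and a probe.
\end{enumerate}
\end{claim}
\begin{proof}
Since $z_y\le t$, we have $E\ge K-\sigma_{10}t-c_0f-(c_1-c_0)\Delta$. Inserting \eqref{eq:drift} and Claim~\ref{cla:c} gives
\begin{equation}\label{eq:margin}
E\ge h(\rho+\rho')\max\{\Delta-f,\,-\Delta\}-O\big(\tfrac hH(|\Delta|+f+1)\big).
\end{equation}
We distinguish four cases.

\emph{Case 1: either $f\le1$ and $\Delta\notin[0,f]$, or $f\ge2$ and $|\Delta|\ge2f$.} Then $\max\{\Delta-f,-\Delta\}\ge(|\Delta|+f+1)/5$. So \eqref{eq:margin} gives $E>0$ for large $H$.

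\emph{Case 2: either $f\ge2$ and $|\Delta|<2f$, or $f=1$, $\Delta\in\{0,1\}$, and $t\ge R$.} In both situations $t\ge Rf$, because forks are more than $2R$ apart. By \eqref{eq:long} and $R=h$, we get $E\ge Hhf/2-H-O(hf)>0$ for large $H$.

\emph{Case 3: $f=1$, $\Delta\in\{0,1\}$, and $t<R$.} By separation, $y'$ contains no slot of a probe, so $z_y=t$. Change every slot of $x'$ to $1$, and keep the operations of the alignment. The result is again a piece, since the markers of $x$ contain no slots.

Changing one letter of $x'$ from $0$ to $1$ changes the cost by $\sigma_{10}$ if it is paired with $0$, by $-\sigma_{01}$ if it is paired with $1$, and by $\alpha_1-\alpha_0$ if it is deleted. By \eqref{eq:normal}, each of these is at most $\sigma_{10}$. The new piece therefore costs at most $K+\sigma_{10}z_x$. The definition of $c_\Delta$ yields $K+\sigma_{10}z_x-\sigma_{10}t\ge c_\Delta$, which says that $E\ge0$. This is alternative~(a).

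\emph{Case 4: $f=\Delta=0$.} If $t\ge2$, then \eqref{eq:markers} gives $E\ge H(t-1)-\sigma_{10}t>0$ for large $H$. If $t=0$, then $E=K\ge0$.

If $t=1$, then $x'$ and $y'$ agree except possibly in their slots $u$ and $v$. We claim that $K\ge\sigma_{uv}$. This is trivial for $u=v$. For $u\ne v$, the string $x'$ has one more $u$ and one fewer $v$ than $y'$. An alignment that never pairs a $u$ of $x'$ with a $v$ of $y'$ must therefore delete a $u$ from $x'$ and a $v$ from $y'$. This costs at least $\alpha_u+\beta_v\ge\sigma_{uv}$ by \eqref{eq:normal}. So $E$ is at least the quantity \eqref{eq:slot}, which gives alternative~(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:editgadget}]
Suppose that $\delta(x,y)\le C$, and cut an optimal alignment into pieces. By Claim~\ref{cla:excess}, all of them have excess $0$. Let the walk skip at a fork exactly if the piece containing that fork has drift $1$. All other pieces have drift $0$. So every cut in block $j$ of $y$ lies in block $i_j$ of $x$, and the walk ends at $|\xi|$. The slot of a probe $j$ lies in a piece of type~(b), together with the slot of block $i_j$. Thus $\xi[i_j]=1$, and the walk is safe.

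Conversely, take a safe and $R$-clean walk. For each fork $j$, let $\Delta=i_{j+1}-i_j-1$, and take a piece with $t<R$ that attains $c_\Delta$. Place it so that its fork is at cell $j$. If it then starts in block $j_0$ of $y$, start it in block $i_{j_0}$ of $x$; it ends in blocks $j_0+t$ and $i_{j_0+t}$. Its slots lie within distance $R$ of $j$ and of $i_j$. By separation and cleanliness, they belong to no probe and no hole, so the substrings of $x$ and $y$ are exactly those of the chosen piece.

These pieces are disjoint and have excess $0$. Outside them, $x$ and $y$ agree except in the slots, and we pair them letter by letter. This pairs the slot of block $j$ with the slot of block $i_j$. By safety and \eqref{eq:slot}, these parts have excess $0$ as well. The resulting alignment has cost $C$.
\end{proof}

\section{Dynamic Time Warping}\label{sec:dtw}

Fix a dissimilarity $d$ on three points, which we call $\bot,0,1$. Let $d_{\min}$ and $d_{\max}$ be its smallest and largest nonzero values, and let $\lambda=\lceil3d_{\max}/d_{\min}\rceil$. For a binary string $x$, obtain $\pad(x)$ by inserting the \emph{separator} $\bot^\lambda$ between any two letters and at both ends. Let $\delta$ be the edit distance with $\alpha_a=d(a,\bot)$, $\beta_b=d(\bot,b)$, and $\sigma_{ab}=d(a,b)$. The following lemma adapts the reduction of~\cite{Kus19}.

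\begin{lem}\label{lem:dtw}
We have $\dDTW(\pad(x),\pad(y))=\delta(x,y)$, and this table is order-sensitive. Hence DTW under $d$ admits a walk gadget.
\end{lem}
\begin{proof}
An alignment gives a traversal of the same cost. Between operations both sequences are in separators, where they advance for free. A deleted letter is passed while the other sequence waits on $\bot$, and paired letters are passed together.

Conversely, take a traversal. Join a letter of $x$ and a letter of $y$ by an edge if they are visited together. The edges are ordered along the traversal, and the components of this graph that contain edges are the maximal runs of edges in which consecutive edges share a letter. A component with $e$ edges has $e+1$ letters.

We build an alignment as follows. An isolated letter is deleted; the traversal pays for this when it visits that letter together with $\bot$. A component with one edge becomes a pair. In a component with $e\ge2$ edges, we delete all letters, at cost at most $(e+1)d_{\max}$. Between two consecutive edges of such a component, the traversal holds their common letter against a whole separator. It therefore pays at least $(e-1)\lambda d_{\min}\ge(e+1)d_{\max}$ there. No step of the traversal is charged twice.

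Finally, $w_{00}=\alpha_0+\beta_0$ and $w_{11}=\alpha_1+\beta_1$ are positive, while $w_{01}<\alpha_0+\beta_1$ and $w_{10}<\alpha_1+\beta_0$. So \eqref{eq:hard} holds, and Lemma~\ref{lem:editgadget} applies.
\end{proof}

This completes the proofs of Theorems~\ref{thm:edit}, \ref{thm:dtw}, and~\ref{thm:pair}. For unbalanced curves we use the following special case of the alignment gadget of Bringmann and K\"unnemann.

\begin{lem}[{\cite[Definition 6.2 and Lemma 6.3]{BK}}, with a single curve on the second side]\label{lem:bk}
Let $x_1,\dots,x_m$ and $y$ be one-dimensional curves over the nonnegative integers, with largest value $z>0$. Suppose that all $x_i$ have the same length $\ell$ and the same sum $\zeta$. Let $J$ consist of $3(\ell+|y|)$ copies of the value $2z$. Then
\[
\dDTW(J\,x_1\,J\cdots J\,x_m\,J,\ J\,y\,J)=(m-1)(2z\ell-\zeta)+\min_i\dDTW(x_i,y).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:unbalanced}]
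Use the construction of Lemma~\ref{lem:sat} with $B=\emptyset$, so that $|A|=n-\lfloor\log(sn)\rfloor$. For each assignment $a$ to $A$, form a separate text consisting of two copies of the section for $a$. Allow only the shifts that start at an entry $u<2^k$ of the first copy. The formula is satisfiable if and only if one of these $O(2^n/(sn))$ instances is positive.

All instances have the same pattern and the same shifts. Their texts have the same length and the same number of zeroes, because every bit of a record is accompanied by its complement. Apply Theorem~\ref{thm:framework} to DTW on $\{0,1,2\}$. We obtain curves $x_a$ with equal letter counts, a single curve $y$, and a single threshold. All these curves have length $O(sn\log^5s)$. Lemma~\ref{lem:bk} with $z=2$ combines them into the required instance.

For the last statement, start from a formula with $n_0$ variables and size $2^{o(n_0)}$. Take the OR over all restrictions of $\lfloor\gamma n_0/(1+\gamma)\rfloor$ variables. This leaves $n=n_0/(1+\gamma)+O(1)$ variables and gives size $s=2^{\gamma n+o(n)}$. The two curves have lengths $N=2^{n+o(n)}$ and $M=2^{\gamma n+o(n)}$, so $NM=2^{n_0+o(n_0)}$. Building them takes time $2^{n+o(n)}$, so an $O((NM)^{1-\eps})$ algorithm refutes Formula-SETH.
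\end{proof}

\section{Conclusion}

Every fixed edit distance is either determined by the letter counts or as hard as the satisfiability of large formulas, and the same hardness holds for DTW on any three points. For all sizes $s\le2^n$, our reduction matches the cost of exhaustive search up to a factor polynomial in $n$.

Several stronger statements remain unproved. First, the ideal string length would be $\sqrt{2^ns}\,\log^{O(1)}s$. We lose a factor $\sqrt n$ because the walk passes $n$ entries to look up one variable. Removing it would lower the barrier to $\log^{4+\eps}N$, which would still be short of the upper bound. Second, our corridors are planar, and we do not know how to simulate general branching programs of size $2^{o(n)}$, or general circuits. Third, Theorem~\ref{thm:unbalanced} uses four values, and we do not know whether three suffice. Finally, we have no reduction in the opposite direction, so it is open whether the hard cases of the classification are equivalent to each other or to LFH.

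\end{document}
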